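\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ran}{ran}

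\title[Conformal Dimension Obstructs Stability]{Conformal Dimension Obstructs Stability in Unnormalized Schatten $p$-norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Glebe asked whether higher cohomology obstructs stability in an unnormalized Schatten $p$-norm for any group. We show that for a torsion-free residually finite hyperbolic group, every nonzero rational class of positive even degree does so once $p$ exceeds the conformal dimension $Q$ of the boundary. We also find an obstruction that requires no cohomology class. A residually finite hyperbolic group that is not virtually free is unstable whenever $2\le Q<p$ or $p\le Q<2$. Hence such a hyperbolic group is stable for all finite $p$ exactly when it is virtually free. It follows that stability depends on $p$: cocompact lattices in $F_4^{-20}$ are Frobenius stable, but are unstable for every $p>22$. We show further that infinitely many of the notions of Schatten stability are pairwise inequivalent.
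\end{abstract}

\maketitle

\section{Introduction}

Fix $1\le p<\infty$. A countable group is {\em stable in the unnormalized Schatten $p$-norm}, or {\em $p$-stable}, if unitary matrix valued functions on it with small multiplicative defect in that norm can be corrected to representations by a perturbation that is small in that norm (Definition~\ref{stability}). The case $p=2$ is {\em Frobenius stability}, and the analogous property for the operator norm is {\em matricial stability}.

De Chiffre, Glebsky, Lubotzky, and Thom proved that vanishing of 2-cohomology with unitary coefficients implies Frobenius stability~\cite{DGLT}, and Lubotzky and Oppenheim carried the method to other exponents~\cite{LO}. In the opposite direction, Dadarlat proved that a nonzero group $H^{2k}(\Gamma;\Q)$, $k>0$, rules out matricial stability for a large class of groups~\cite{Dad}. For finite $p$, the topological arguments for instability have rested on 2-cohomology and have needed $p>1$~\cite{nilpotent}\cite{cup}\cite{DG}. Even 2-cohomology is not always an obstruction~\cite{BLSW}.

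Glebe asked whether higher cohomology can be used to show that some group is not $p$-stable~\cite{Glebe}. He proved that the Chern character $\ch_k$ behind Dadarlat's argument vanishes when $p\le k$. For $p>k$ it can be nonzero on $\Z^{2k}$, but that group is already unstable because of its 2-cohomology. Two basic problems are thus left open: whether there are obstructions beyond degree two, and whether $p$-stability depends on the finite exponent $p$. We solve both. The relevant invariant turns out to be the (Ahlfors regular) conformal dimension $Q=Q(\Gamma)$ of the boundary of a hyperbolic group. Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a residually finite hyperbolic group that is not virtually free. Then $\Gamma$ is not $p$-stable in either of the following cases:
\begin{enumerate}
\item $2\le Q<p<\infty$;
\item $1\le p\le Q<2$.
\end{enumerate}
\end{theorem}

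No assumption is made on the cohomology of $\Gamma$. Case (1) covers all residually finite hyperbolic groups of virtual cohomological dimension at least three, and all infinite ones with property~(T). Since $Q\ge1$, one of the two ranges is always nonempty, and we obtain a classification.

\begin{corollary}\label{classification}
For a residually finite hyperbolic group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is virtually free.
\item $\Gamma$ is $p$-stable for every $1\le p<\infty$.
\item $\Gamma$ is $1$-stable, and is $p$-stable for some finite $p>Q$.
\end{enumerate}
\end{corollary}

Next we show that Dadarlat's theorem holds in Schatten norms above the conformal dimension. We write $E_{\rho_n}$ for the vector bundle associated with an asymptotic homomorphism $\rho_n$ (Definition~\ref{bundle}).

\begin{theorem}\label{chern}
Let $\Gamma$ be a torsion-free residually finite hyperbolic group, and let $1\le p<\infty$ with $p>Q$. For every class $x\in K^0(B\Gamma)$ of rank zero there are a Schatten $p$-asymptotic homomorphism $\rho_n$ and finite-dimensional representations $\pi_n$ such that
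$$[E_{\rho_n}]-[E_{\pi_n}]=x\quad\text{for all }n.$$
Consequently, for $k\ge1$, every class in $H^{2k}(\Gamma;\Q)$ has a positive multiple of the form $\ch_k(E_{\rho_n})$. If $H^{2k}(\Gamma;\Q)\ne0$, then $\Gamma$ is not $p$-stable.
\end{theorem}

The next corollary answers Glebe's question with groups for which 2-cohomology is of no use.

\begin{corollary}\label{F4}
Let $\Gamma$ be a torsion-free cocompact lattice in the isometry group $F_4^{-20}$ of the Cayley hyperbolic plane. Then $\Gamma$ is Frobenius stable, and all its finite index subgroups have zero rational 2-cohomology. For every finite $p>22$ it has a Schatten $p$-asymptotic homomorphism with $\ch_8(E_{\rho_n})\ne0$, so it is not $p$-stable.
\end{corollary}

To our knowledge, no group was previously shown to be stable for one finite exponent and unstable for another. The change can in fact occur arbitrarily late.

\begin{theorem}\label{thresholds}
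For all $1<p_0\le p_1<\infty$ there is a finitely presented residually finite group that is $p$-stable for every $p\in[p_0,p_1]$, and is not $p$-stable for any sufficiently large finite $p$. In particular, infinitely many of the notions of $p$-stability are pairwise inequivalent.
\end{theorem}

Finally, the method applies to the trace norm, where by~\cite{Glebe} all rational Chern characters of positive degree vanish.

\begin{theorem}\label{trace}
Let $\Gamma$ be a one-ended residually finite group with a finite two-dimensional classifying space and $b_2^{(2)}(\Gamma)=0$. Then $\Gamma$ is not $1$-stable.
\end{theorem}

This includes $\Z^2$, all infinite closed surface groups, the groups $BS(1,n)$, and, by~\cite{DL}, all one-ended torsion-free residually finite one-relator groups.

We do not determine the whole set of stable exponents. For instance, our results say nothing about $2<p\le22$ for the lattices in Corollary~\ref{F4}. If $Q<2$, they give instability for $p>Q$ only under the hypotheses of Theorem~\ref{chern}.

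Section~2 collects definitions and the results we quote. Section~3 shows that $p$-stability constrains the $\ell^p$-cohomology of any finitely presented residually finite group. Section~4 relates this constraint to the conformal dimension. Section~5 constructs the bundles in Theorem~\ref{chern}, and Section~6 proves the statements above.

The idea behind Theorem~\ref{main} is as follows. Stability forces almost closed 1-cochains on finite quotients to be uniformly $\ell^p$-close to closed ones. We place many copies of a truncated $\ell^p$-cocycle on a finite quotient with random signs, correct the sum, and extract one copy by averaging. For $p>2$, Bessel's inequality makes the result square summable. So $\ell^2$-cocycles are dense in $\ell^p$-cocycles, and this is impossible when $2\le Q<p$. A dual argument treats $p<2$.

Several ingredients come from earlier work. Linearizing the relators is the method of~\cite{DGLT}, and the passage from finite quotients to $\Gamma$ is in the spirit of L\"uck's approximation theorem~\cite{Luck}. The links between $\ell^p$-cohomology, modulus, and conformal dimension are due to Pansu, Bourdon, Pajot, and Kleiner~\cite{Pansu}\cite{BP}\cite{BK}. Emerson and Nica obtained finitely summable Fredholm modules from the boundary action~\cite{EN}, and Lemma~\ref{summable} is a variant of their construction. Moving such data to finite covers follows Gromov and Lawson~\cite{GL} and Dadarlat~\cite{Dad}. The stability half of Theorem~\ref{thresholds} uses the method of almost commuting projections from~\cite{DJ} and~\cite{LO}.

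\section{Preliminaries}

We write $\|M\|_p=\Tr(|M|^p)^{1/p}$ for the Schatten norm, $\|M\|_\infty$ for the operator norm, $\cS_p$ for the Schatten class, and $\cK$ for the compact operators. For functions, $\|\cdot\|_p$ is the $\ell^p$-norm with respect to counting measure. The conjugate exponent of $p$ is $p'$.

\begin{definition}\label{stability}
A {\em Schatten $p$-asymptotic homomorphism} is a sequence of functions $\rho_n:\Gamma\to U(k_n)$ with $\|\rho_n(gh)-\rho_n(g)\rho_n(h)\|_p\to0$ for all $g,h\in\Gamma$. The group $\Gamma$ is {\em $p$-stable} if for each such sequence there are representations $\psi_n:\Gamma\to U(k_n)$ with $\|\rho_n(g)-\psi_n(g)\|_p\to0$ for all $g\in\Gamma$.
\end{definition}

\begin{remark}\label{epsilon}
Suppose that $\Gamma=\langle S\mid R\rangle$ is finitely presented and $p$-stable. Then there is $\varepsilon>0$ with the following property, in every dimension. If unitaries $(v_s)_{s\in S}$ satisfy $\|w(v)-1\|_p\le\varepsilon$ for all $w\in R$, then there is a representation $\sigma$ of $\Gamma$ with $\|\sigma(s)-v_s\|_p\le1$ for all $s\in S$. Otherwise, evaluating a fixed word for each group element on a sequence of counterexamples would violate Definition~\ref{stability}.
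\end{remark}

\begin{theorem}[{\cite[Sections 3 and 5]{DGLT}, \cite{LO}}]\label{criterion}
Let $\Gamma$ be finitely presented and $1\le p<\infty$. Suppose that $H^2(\Gamma,V)=0$ whenever $V$ is a Banach ultraproduct of spaces $(M_{k_n},\|\cdot\|_p)$ on which $\Gamma$ acts by conjugation through a Schatten $p$-asymptotic homomorphism. Then $\Gamma$ is $p$-stable.
\end{theorem}

From now on $\Gamma=\langle S\mid R\rangle$ is a finite presentation, $e$ is the identity, and $|x|$ is the word length. The regular representation is taken in the form $(\lambda(g)f)(x)=f(xg)$. It commutes with the left translations $(g\cdot f)(x)=f(g^{-1}x)$. We identify $(x,s)\in\Gamma\times S$ with the edge of the Cayley graph from $x$ to $xs$.

\begin{definition}
For $f:\Gamma\to\R$ put $df(x,s)=f(xs)-f(x)$. For $c:\Gamma\times S\to\R$ and $w\in R$, let $Tc(x,w)$ be the signed sum of $c$ along the loop that starts at $x$ and is labeled by $w$. Put
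$$Z_p=\{c\in\ell^p(\Gamma\times S):Tc=0\}.$$
\end{definition}

The Cayley complex is simply connected, so $Tc=0$ if and only if $c=df$ for some $f$. Thus $Z_p$ consists of the differentials of functions of finite $p$-energy, and $Z_p/\overline{d\ell^p(\Gamma)}$ is the first reduced $\ell^p$-cohomology.

\begin{definition}
A {\em $\Gamma$-operator} is a map $A:\R^{\Gamma\times I}\to\R^{\Gamma\times J}$, with $I$ and $J$ finite, given by a matrix with entries in $\lambda(\R\Gamma)$. The same matrix defines an operator $A_G$ for each quotient $G$ of $\Gamma$. For $1\le r\le\infty$, we say that $A$ has an {\em $\ell^r$ gap with constant $C$} if for every finite quotient $G$ and every $c\in\R^{G\times I}$ there is $y\in\ker A_G$ with
$$\|c-y\|_r\le C\|A_Gc\|_r.$$
\end{definition}

Both $d$ and $T$ are $\Gamma$-operators, and so is the transpose $A^*$ of a $\Gamma$-operator $A$. A gap is a bound on the inverse of the isomorphism $\ell^r/\ker A_G\to\ran A_G$. The dual of this isomorphism is $\ell^{r'}/\ker A_G^*\to\ran A_G^*$. Hence if $A$ has an $\ell^r$ gap, then $A^*$ has an $\ell^{r'}$ gap.

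Now let $\Gamma$ be hyperbolic. We put $\bar\Gamma=\Gamma\cup\partial\Gamma$ and fix a visual metric $\operatorname{dist}$ on $\partial\Gamma$, with parameter $a>1$. The {\em conformal dimension} $Q$ is the infimum of the Hausdorff dimensions of Ahlfors regular metrics quasisymmetric to this one. For virtually free groups we set $Q=0$. Let
$$\cA_p=\{F\in C(\bar\Gamma,\R):dF\in\ell^p\}.$$
This algebra contains the constants and the finitely supported functions, and it is closed under composition with Lipschitz functions.

\begin{definition}
Let $V_k$ be a maximal $2^{-k}$-separated subset of $\partial\Gamma$, and put $B_\zeta=B(\zeta,2^{-k})$ for $\zeta\in V_k$. A function $\varrho:V_k\to[0,\infty)$ is {\em $\delta$-admissible} if $\sum_{B_\zeta\cap\gamma\ne\emptyset}\varrho(\zeta)\ge1$ for every curve $\gamma\subseteq\partial\Gamma$ of diameter at least $\delta$. The {\em combinatorial modulus} $\Mod_q(\delta,k)$ is the infimum of $\sum_\zeta\varrho(\zeta)^q$ over such functions.
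\end{definition}

\begin{theorem}\label{known}
Let $\Gamma$ be hyperbolic and not virtually free.
\begin{enumerate}
\item If $p>Q$, then $\cA_p$ separates the points of $\partial\Gamma$ \cite{BP}.
\item Suppose that $\Gamma$ is one-ended and $q\ge1$. If $\Mod_q(\delta,k)\to0$ as $k\to\infty$ for every $\delta>0$, then $Q<q$ \cite{BK}\cite{Car}.
\item Some one-ended vertex group of a Stallings--Dunwoody decomposition of $\Gamma$ has conformal dimension $Q$; see \cite[Section 1]{CM}. This subgroup is quasiconvex, and $Q\ge1$.
\item If $\Gamma$ is virtually torsion-free, its virtual cohomological dimension is $1+\dim\partial\Gamma\le1+Q$ \cite{BM}.
\end{enumerate}
\end{theorem}

Part (2) combines two results. The critical exponent of the modulus equals $Q$, by work of Keith--Kleiner and of Carrasco~\cite{Car}. At the critical exponent the modulus is bounded below, by the submultiplicativity inequality of~\cite[Section 3]{BK}.

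By (1) and the Stone--Weierstrass theorem, $\cA_p$ is dense in $C(\bar\Gamma,\R)$ when $p>Q$. Approximating, truncating, and normalizing, one then finds a partition of unity in $\cA_p$ subordinate to any finite open cover of $\bar\Gamma$.

\begin{definition}\label{bundle}
Let $X$ be a finite complex that models $B\Gamma$. Choose a \v Cech cocycle $g_{ij}$ for its universal cover and subordinate functions $\chi_i$ with $\sum\chi_i^2=1$. The Mishchenko projection is
$$\fq=\sum_{i,j}\chi_i\chi_j\otimes g_{ij}\otimes e_{ij}\in C(X)\otimes\C\Gamma\otimes M_N.$$
Let $\chi$ be the indicator function of $\{\operatorname{Re}z>\frac12\}$. For an asymptotic homomorphism $\rho_n$ and large $n$, the bundle $E_{\rho_n}$ is the range of the idempotent $\chi(\rho_n(\fq))$, as in~\cite{Glebe}. For a representation, this is the associated flat bundle.
\end{definition}

\section{Cocycles on Finite Quotients}

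\begin{proposition}\label{gap}
If $\Gamma$ is $p$-stable, where $1\le p<\infty$, then $T$ has an $\ell^p$ gap.
\end{proposition}

\begin{proof}
Let $\varepsilon$ be as in Remark~\ref{epsilon}. Fix a finite quotient $G$ and $c\in\R^{G\times S}$. We may assume that $\|T_Gc\|_p=1$. Write $c_s=c(\cdot,s)$, and regard functions on $G$ as diagonal operators on $\ell^2(G)$.

For $m\in\N$ put $t=\varepsilon m^{-1/p}$, let $\Lambda=\lambda_G\otimes1$ act on $\ell^2(G)\otimes\C^m$, and define
$$v_s=(e^{itc_s}\otimes1)\Lambda(s).$$
For $w\in R$ we have $w(v)=e^{itT_Gc(\cdot,w)}\otimes1$, so $\|w(v)-1\|_p\le tm^{1/p}=\varepsilon$. Hence there is a representation $\sigma$ with $\|\sigma(s)-v_s\|_p\le1$. Write $\sigma(s)=(1+a_s)\Lambda(s)$. Then
$$a_s=(e^{itc_s}-1)\otimes1+b_s,\qquad\|b_s\|_p\le1.$$
In particular $\|a_s\|_p\le K:=1+\varepsilon\|c\|_p$, and $K$ does not depend on $m$. Also $\|a_s\|_\infty\le2$.

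Unitarity gives $\sigma(s)^{-1}=\Lambda(s)^{-1}(1-a_s-a_s^*a_s)$. Expanding $\sigma(w)=1$ therefore yields
\begin{equation}\label{expand}
\sum_{(g,s)}\pm\Lambda(g)a_s\Lambda(g)^{-1}=N_w.
\end{equation}
The sum runs over the edges of the loop $w$ based at $e$, with the signs that define $T$. The term $N_w$ is a signed sum of products of values of $\Lambda$ and of operators $a_s,a_s^*$, with at least two factors of the latter kind in each product. The number and length of these products depend only on $w$.

We now discard the large singular values. Fix $\theta>0$. Each $a_s$ has at most $(K/\theta)^p$ singular values greater than $\theta$. The corresponding left and right singular vectors, for all $s$, lie in $\ell^2(G)\otimes W$ for some $W\subseteq\C^m$ with
$$\dim W\le2|S||G|(K/\theta)^p.$$
Let $P$ be the projection onto $\ell^2(G)\otimes W^\perp$. It commutes with $\Lambda$, and $\|Pa_s\|_\infty,\|Pa_s^*\|_\infty\le\theta$. In each product in $PN_w$, move $P$ next to the first factor $a_s$ or $a_s^*$, and estimate the second such factor in the $p$-norm. This gives $\|PN_w\|_p\le C_R\theta K$, where $C_R$ depends only on $R$.

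Let $m$ be large, and let $\xi_1,\dots,\xi_{m'}$ be an orthonormal basis of $W^\perp$. For an operator $M$ define a function on $G$ by
$$\Phi(M)(x)=\frac1{m'}\sum_{j=1}^{m'}\langle M(\delta_x\otimes\xi_j),\delta_x\otimes\xi_j\rangle.$$
Then $\Phi(f\otimes1)=f$ and $\Phi(\Lambda(g)M\Lambda(g)^{-1})=\lambda_G(g)\Phi(M)$. The $\ell^p$-norm of the diagonal of a matrix is at most its Schatten norm, so Jensen's inequality gives $\|\Phi(M)\|_p\le(m')^{-1/p}\|PM\|_p$.

Define $y(\cdot,s)=t^{-1}\operatorname{Im}\Phi(a_s)$. Using \eqref{expand} and $t^{-1}(m')^{-1/p}=\varepsilon^{-1}(m/m')^{1/p}$, we get
\begin{align*}
\|y(\cdot,s)-t^{-1}\sin(tc_s)\|_p&\le\varepsilon^{-1}(m/m')^{1/p},\\
\|T_Gy(\cdot,w)\|_p&\le C_R\theta K\varepsilon^{-1}(m/m')^{1/p}.
\end{align*}
First let $m\to\infty$, so that $t\to0$ and $m/m'\to1$. Then let $\theta\to0$. Passing to subsequences in the finite-dimensional space $\R^{G\times S}$, we obtain $y$ with $T_Gy=0$ and $\|y-c\|_p\le|S|/\varepsilon$.
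\end{proof}

The second assertion of the next lemma is the central step. It gains summability from the fact that the gap holds on finite sets.

\begin{lemma}\label{signs}
Let $\Gamma$ be residually finite, and let $A:\R^{\Gamma\times I}\to\R^{\Gamma\times J}$ be a $\Gamma$-operator that has an $\ell^r$ gap with constant $C$. For every finitely supported $z$ there is $u\in\ell^r$ such that
$$Au=Az,\qquad\|u\|_r\le2C\|Az\|_r.$$
If $2\le r\le\infty$, then $u$ can be chosen in $\ell^2$.
\end{lemma}

\begin{proof}
Put $\delta=\|Az\|_r$, and let $B\subseteq\Gamma$ be a ball that supports $z$ and $Az$. Take finite quotients $G$ whose kernels decrease to the trivial group, all injective on $B$. Let $\bar z$ be the copy of $z$ on $G$, so that $\|A_G\bar z\|_r=\delta$.

It is enough to solve $A_Gu_G=A_G\bar z$ with $\|u_G\|_r\le2C\delta$ and, when $r\ge2$, with $\|u_G\|_2$ bounded independently of $G$. Indeed, lift the $u_G$ to periodic functions on $\Gamma$ and take a pointwise convergent subsequence. Every finite subset of $\Gamma$ eventually injects into $G$, so the equation and both bounds pass to the limit. For $r<2$ the gap provides $u_G$ directly.

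Let $r\ge2$. Choose a maximal family $g_1,\dots,g_k\in G$ for which the sets $g_iB$ are disjoint. By maximality, $|G|\le k|B|^2$. For each $\sigma\in\{\pm1\}^k$, the gap gives $u_\sigma$ with
$$A_Gu_\sigma=\sum_{i=1}^k\sigma_i\,g_i\cdot A_G\bar z,\qquad\|u_\sigma\|_r\le Ck^{1/r}\delta.$$
Let $\E$ denote the average over $\sigma$, and put $u_i=\E[\sigma_iu_\sigma]$. Then $A_Gu_i=g_i\cdot A_G\bar z$. At each $x\in G\times I$, Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_i|u_i(x)|^2\le\E|u_\sigma(x)|^2.
\end{equation}
Summing over $x$ and using H\"older's inequality,
$$\sum_i\|u_i\|_2^2\le(|I||G|)^{1-2/r}C^2k^{2/r}\delta^2\le kM,\qquad M:=|I||B|^2C^2\delta^2.$$
If $r<\infty$, then \eqref{bessel} also gives
$$\sum_i|u_i(x)|^r\le\Big(\sum_i|u_i(x)|^2\Big)^{r/2}\le\E|u_\sigma(x)|^r,$$
so $\sum_i\|u_i\|_r^r\le k(C\delta)^r$. If $r=\infty$, then $\|u_i\|_\infty\le C\delta$ for all $i$. By Markov's inequality, some $i$ satisfies both $\|u_i\|_2^2\le3M$ and $\|u_i\|_r\le3^{1/r}C\delta\le2C\delta$. Take $u_G=g_i^{-1}\cdot u_i$.
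\end{proof}

\begin{theorem}\label{lp}
Let $\Gamma$ be finitely presented, residually finite, and $p$-stable.
\begin{enumerate}
\item If $2\le p<\infty$, then $Z_2$ is dense in $Z_p$.
\item If $1\le p\le2$, then every $\psi\in\ell^p(\Gamma\times R)$ that lies in the $\ell^2$-closure of $T\ell^2$ belongs to $T\ell^p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $z\in Z_p$, and choose finitely supported $z_n\to z$ in $\ell^p$. Then $\|Tz_n\|_p\to0$. Proposition~\ref{gap} and Lemma~\ref{signs} give $u_n\in\ell^2$ with $Tu_n=Tz_n$ and $\|u_n\|_p\to0$. So $z_n-u_n\in Z_2$ converges to $z$.

(2) First, $T\ell^p$ is closed. An element of its closure can be written as $\sum Tz_n$, with each $z_n$ finitely supported and $\sum\|Tz_n\|_p<\infty$. By Lemma~\ref{signs} it equals $T(\sum u_n)$, where $\sum\|u_n\|_p<\infty$. By the Hahn--Banach theorem it now suffices to show that $\langle\psi,z\rangle=0$ whenever $z\in\ell^{p'}$ and $T^*z=0$.

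Put $z_n(x,w)=\max\{0,1-|x|/n\}z(x,w)$. The cutoff is $\frac1n$-Lipschitz, so $\|T^*z_n\|_{p'}=O(1/n)$, also when $p'=\infty$. The operator $T^*$ has an $\ell^{p'}$ gap, and $p'\ge2$. Lemma~\ref{signs} gives $u_n\in\ell^2$ with $T^*(z_n-u_n)=0$ and $\|u_n\|_{p'}\to0$. Since $z_n-u_n$ is square summable, it is orthogonal to the closure of $T\ell^2$. Therefore
$$\langle\psi,z\rangle=\lim_n\langle\psi,z_n\rangle=\lim_n\langle\psi,u_n\rangle=0.\qedhere$$
\end{proof}

We will use part (2) in the following form.

\begin{lemma}\label{project}
Let $\Gamma$ be as in Theorem~\ref{lp}, with $1\le p<2$, and put $\frac1r=\frac1p-\frac12$. Let $\Theta$ be a $\Gamma$-operator on $\R^{\Gamma\times R}$ such that $\Theta T=T$, and such that $\Theta\delta_{e,w}$ lies in the $\ell^2$-closure of $T\ell^2$ for all $w\in R$. Then there are $u_w\in\ell^p(\Gamma\times S)$ and $C<\infty$ such that, for every finitely supported $z$, the cochain
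$$\Pi z=z-\sum_{x\in\Gamma,\,w\in R}Tz(x,w)\;x\cdot u_w$$
belongs to $Z_p$ and satisfies $\|\Pi z-z\|_r\le C\|Tz\|_2$.
\end{lemma}

\begin{proof}
By Theorem~\ref{lp}, choose $u_w\in\ell^p$ with $Tu_w=\Theta\delta_{e,w}$. The sum defining $\Pi z$ is finite, so $\Pi z\in\ell^p$. Both $T$ and $\Theta$ commute with left translations, so $T\Pi z=Tz-\Theta Tz=0$. Each component of $z-\Pi z$ is a sum of convolutions $Tz(\cdot,w)*u_w(\cdot,s)$. Young's inequality $\|f*u\|_r\le\|f\|_2\|u\|_p$ gives the estimate.
\end{proof}

\section{Functions of Finite Energy}

In this section $\Gamma$ is hyperbolic and not virtually free. For each $\xi\in\partial\Gamma$, fix a geodesic ray $e=\xi_0,\xi_1,\xi_2,\dots$ converging to $\xi$. We use three standard facts. The convergence $\xi_n\to\xi$ in $\bar\Gamma$ is uniform in $\xi$. Each set $\{\xi:\xi_n=x\}$ has diameter at most $C_0a^{-n}$, for a constant $C_0$. Conversely, a bound on $a^n\operatorname{dist}(\xi,\eta)$ gives a bound on $|\xi_n^{-1}\eta_n|$.

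A function of small $r$-energy need not be uniformly small. It is, however, small somewhere above every curve.

\begin{lemma}\label{curve}
Let $1\le r<\infty$ and $t>0$. There is a constant $C_t$ with the following property. If $h:\Gamma\to\R$ satisfies $h(e)=0$, if $\gamma\subseteq\partial\Gamma$ is a curve of diameter at least $t$, and if $n\in\N$, then some $\xi\in\gamma$ satisfies $|h(\xi_n)|\le C_t\|dh\|_r$.
\end{lemma}

\begin{proof}
Fix $\xi^0\in\gamma$ and an integer $M\ge a^n$. As $\gamma$ is connected, there are points $\xi^j\in\gamma$ with $\operatorname{dist}(\xi^0,\xi^j)=jt/(2M)$ for $0\le j<M$. Let $\mu$ be the uniform probability measure on these points. A set of diameter at most $\kappa$ has measure at most $2\kappa/t+1/M$. Hence for $i\le n$ and $x\in\Gamma$,
$$\mu\{\xi:\xi_i=x\}\le C'a^{-i},\qquad C'=2C_0/t+1.$$
By Jensen's inequality,
$$\int|h(\xi_n)|\,d\mu\le\sum_{i=0}^{n-1}\Big(\int|h(\xi_{i+1})-h(\xi_i)|^r\,d\mu\Big)^{1/r}\le\sum_{i=0}^\infty(C'a^{-i})^{1/r}\|dh\|_r.\qedhere$$
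\end{proof}

\begin{proposition}\label{modulus}
Let $1\le q,r<\infty$. Suppose that a family $\mathcal F\subseteq C(\bar\Gamma,\R)$ separates the points of $\partial\Gamma$, and that
$$\inf_{z\in Z_q}\|dF-z\|_r=0\quad\text{for all }F\in\mathcal F.$$
Then $Q<q$.
\end{proposition}

\begin{proof}
Restricting a function to a finitely generated subgroup increases its $q$-energy and $r$-energy by at most a fixed factor. The compactification of a quasiconvex subgroup embeds in $\bar\Gamma$. So the hypothesis passes to quasiconvex subgroups, and by Theorem~\ref{known}(3) we may assume that $\Gamma$ is one-ended. Fix $\delta>0$. We will show that $\Mod_q(\delta,k)\to0$, which suffices by Theorem~\ref{known}(2).

By compactness there are $F_1,\dots,F_m\in\mathcal F$ and $c>0$ such that
$$\max_i|F_i(\xi)-F_i(\eta)|\ge5c\quad\text{whenever }\operatorname{dist}(\xi,\eta)\ge\delta.$$
Choose $0<t\le\delta$ and $n_0$ such that $|F_i(\xi'_n)-F_i(\xi)|\le c$ for all $i$ whenever $\operatorname{dist}(\xi,\xi')\le t$ and $n\ge n_0$. By hypothesis there are functions $f_i$ with
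$$df_i\in\ell^q,\qquad f_i(e)=F_i(e),\qquad C_t\|d(f_i-F_i)\|_r\le c.$$

Let $\gamma$ be a curve of diameter at least $\delta$, and let $n\ge n_0$. Pick $\xi,\eta\in\gamma$ and $i$ with $|F_i(\xi)-F_i(\eta)|\ge5c$. Each of the closed $t$-balls about $\xi$ and $\eta$ contains a subcurve of $\gamma$ of diameter at least $t$. Applying Lemma~\ref{curve} to $f_i-F_i$ on these two subcurves, we find $\xi',\eta'\in\gamma$ such that
\begin{equation}\label{oscillation}
|f_i(\xi'_n)-f_i(\eta'_n)|\ge c.
\end{equation}

Given a large $k$, choose $n$ with $a^{-n}\le2^{-k}<a^{1-n}$. There is $D$, independent of $k$, such that $|\xi_n^{-1}\eta_n|\le D$ whenever $\operatorname{dist}(\xi,\eta)\le2^{1-k}$. Define
$$\omega(x)=\sum_{i=1}^m\max_{|g|\le D}|f_i(xg)-f_i(x)|.$$
Then $\omega\in\ell^q(\Gamma)$. Since $\gamma$ is connected, $\xi'$ and $\eta'$ are joined by a chain of distinct balls $B_\zeta$ that meet $\gamma$, in which consecutive balls intersect. Summing along this chain and using \eqref{oscillation} gives
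$$c\le2\sum_{B_\zeta\cap\gamma\ne\emptyset}\omega(\zeta_n).$$
So $\zeta\mapsto2\omega(\zeta_n)/c$ is $\delta$-admissible. The boundary is a doubling space, so the fibers of the map $V_k\to\Gamma$, $\zeta\mapsto\zeta_n$, have cardinality bounded independently of $k$. Thus $\Mod_q(\delta,k)$ is at most a constant times $\sum_{|x|=n}\omega(x)^q$, which tends to zero.
\end{proof}

The next lemma is a simple case of Bourdon's vanishing theorem for higher $\ell^p$-cohomology~\cite{Bou}. We include a direct proof.

\begin{lemma}\label{degree2}
Let $p>Q$, and let $\alpha:\Gamma\times S\to\R$ be any function for which $T\alpha$ is finitely supported. Then $T\alpha\in T\ell^p$.
\end{lemma}

\begin{proof}
Let $\alpha(x,y)$ be the signed sum of $\alpha$ along a geodesic from $x$ to $y$. Such a geodesic stays at distance at least $(x|y)$ from $e$, where $(x|y)$ is the Gromov product. Geodesic triangles are uniformly thin, so each can be filled by relators within a fixed distance of it. Hence there is $L$ such that, on any set of points whose pairwise Gromov products are at least $L$, the number $\alpha(x,y)$ does not depend on the geodesic and
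\begin{equation}\label{additive}
\alpha(x,y)+\alpha(y,z)=\alpha(x,z).
\end{equation}

Fix $L'$ much larger than $L$ and the hyperbolicity constant. Cover $\bar\Gamma$ by finitely many open sets $U_i$, each of which is either a single vertex or has all Gromov products between its vertices at least $L'$. Choose a vertex $x_i\in U_i$ and a subordinate partition of unity $\varphi_i\in\cA_p$. Put
$$f(x)=\sum_i\varphi_i(x)\alpha(x_i,x).$$
Let $(x,y)$ be an edge far from $e$, and choose $j$ with $\varphi_j(x)>0$. By hyperbolicity, \eqref{additive} applies to the set consisting of $x$, $y$, and the $x_i$ with $\varphi_i(x)+\varphi_i(y)>0$. Since $\sum_i\varphi_i=1$, we obtain
$$f(y)-f(x)=\alpha(x,y)+\sum_i(\varphi_i(y)-\varphi_i(x))\,\alpha(x_i,x_j).$$
There are only finitely many numbers $\alpha(x_i,x_j)$, and each $d\varphi_i$ is in $\ell^p$. So $\alpha-df\in\ell^p$, and $T(\alpha-df)=T\alpha$.
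\end{proof}

\section{Almost Flat Bundles from the Boundary}

In this section $\Gamma$ is torsion-free, hyperbolic, and not free. Let $\tilde X$ be a contractible Rips complex of $\Gamma$, and put $X=\Gamma\backslash\tilde X$. Consider the extension
\begin{equation}\label{extension}
0\to C_0(\tilde X)\rtimes\Gamma\to C(\tilde X\cup\partial\Gamma)\rtimes\Gamma\to C(\partial\Gamma)\rtimes\Gamma\to0.
\end{equation}
Its ideal is Morita equivalent to $C(X)$. The following is part of the Gysin sequence of Emerson and Meyer. Their Baum--Connes hypothesis holds for hyperbolic groups by~\cite{Laf}.

\begin{theorem}[\cite{EM}]\label{gysin}
The image of the boundary map $K_1(C(\partial\Gamma)\rtimes\Gamma)\to K^0(X)$ of \eqref{extension} contains every class of rank zero.
\end{theorem}

Let $Y$ be a compact space, and let $\mathbf e,\mathbf e'$ be idempotents in the multiplier algebra of $C(Y,\cK)$ with $\mathbf e-\mathbf e'\in C(Y,\cK)$. We write $[\mathbf e',\mathbf e]\in K^0(Y)$ for the index of the Fredholm family $\mathbf e:\ran\mathbf e'\to\ran\mathbf e$. This class is natural in $Y$.

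\begin{lemma}\label{summable}
Let $p>Q$, and let $x\in K^0(X)$ have rank zero. There are $m\in\N$ and a unitary representation $\pi'$ on $\ell^2(\Gamma)^m$ such that, with $\pi=\lambda^{\oplus m}$,
$$\pi'(g)-\pi(g)\in\cS_p\ \text{ for all }g\in\Gamma,\qquad[\pi'(\fq),\pi(\fq)]=x.$$
\end{lemma}

\begin{proof}
Let $\cB$ be the $C^*$-algebra on $\ell^2(\Gamma)$ generated by $C(\bar\Gamma)$ and the left translations. It contains $\cK$, and there is a natural map $C(\partial\Gamma)\rtimes\Gamma\to\cB/\cK$. Put
$$\cB_p=\{U\in\cB:[U,\lambda(g)]\in\cS_p\text{ for all }g\in\Gamma\}.$$
This $*$-algebra contains $\cA_p$ and the left translations, so it is dense in $\cB$. It also contains the finite rank operators. The matrix algebras over $\cB_p$ are closed under holomorphic functional calculus, because $[(z-U)^{-1},M]=(z-U)^{-1}[U,M](z-U)^{-1}$.

We describe the boundary map concretely. The middle algebra of \eqref{extension} acts on the flat Hilbert bundle $\ran\lambda(\fq)=\tilde X\times_\Gamma\ell^2(\Gamma)$. Over $\tilde x\in\tilde X$, a function $F$ acts as multiplication by $g\mapsto F(g\tilde x)$, and $\Gamma$ acts by left translations. This action identifies the ideal with the sections of the bundle of compact operators, and so implements the Morita equivalence. Modulo compact operators, the action of $F$ does not depend on $\tilde x$.

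Now let $v\in M_m(C(\partial\Gamma)\rtimes\Gamma)$ be invertible, and let $U\in M_m(\cB)$ lift its image in $M_m(\cB/\cK)$. In every flat local trivialization, the family $\pi(\fq)(U\otimes1)\pi(\fq)$ on $\ran\pi(\fq)$ equals $U$ modulo compact operators. So the index of this family is the image of $[v]$ under the boundary map, up to a sign convention.

By Theorem~\ref{gysin} we can choose $U$ so that this index is $x$. After a small perturbation, $U\in M_m(\cB_p)$. The Fredholm index of $U$ is the rank of $x$, which is zero. After a finite rank perturbation $U$ is invertible, and after replacing it by $U(U^*U)^{-1/2}$ it is unitary. These changes preserve both the index of the family and membership in $M_m(\cB_p)$.

Put $\pi'=U\pi U^*$. Then $\pi'(g)-\pi(g)\in\cS_p$. The operator $U\otimes1$ maps $\ran\pi(\fq)$ isomorphically onto $\ran\pi'(\fq)$, so $[\pi'(\fq),\pi(\fq)]=x$.
\end{proof}

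\begin{proposition}\label{transplant}
Suppose that $\Gamma$ is residually finite, and let $\pi,\pi'$ be as in Lemma~\ref{summable}. There are a Schatten $p$-asymptotic homomorphism $\rho_n$ and finite-dimensional permutation representations $\pi_n$ with
$$[E_{\rho_n}]-[E_{\pi_n}]=[\pi'(\fq),\pi(\fq)]\quad\text{for all }n.$$
\end{proposition}

\begin{proof}
Choose finite quotients $G_n$ and transversals $D_n\subseteq\Gamma$ for them such that every finite set lies in $D_n$ for large $n$. Identify $\ell^2(G_n)^m$ with $H_n=\ell^2(D_n)^m$, and let $P_n$ be the projection of $\ell^2(\Gamma)^m$ onto $H_n$. Let $\pi_n$ be $\lambda_{G_n}^{\oplus m}$ on $H_n$ and trivial on $H_n^\perp$. Then $\pi_n(g)\to\pi(g)$ in the $*$-strong topology.

The unitaries $k_g=\pi'(g)\pi(g)^{-1}$ lie in $1+\cS_p$ and satisfy
$$k_{gh}=k_g\,\pi(g)k_h\pi(g)^{-1}.$$
Write $k_g=\exp(ib_g)$ with $b_g\in\cS_p$ self-adjoint, and define
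$$k_{g,n}=\exp(iP_nb_gP_n),\qquad\rho_n(g)=k_{g,n}\pi_n(g).$$
Each $\rho_n(g)$ is a unitary that preserves $H_n$ and is the identity on $H_n^\perp$. We have $\|k_{g,n}-k_g\|_p\to0$. Multiplying a fixed element of $\cS_p$ by a bounded $*$-strongly convergent sequence gives a sequence that converges in $\cS_p$. Therefore
$$\|\rho_n(gh)-\rho_n(g)\rho_n(h)\|_p=\|k_{gh,n}-k_{g,n}\pi_n(g)k_{h,n}\pi_n(g)^{-1}\|_p\to0.$$
For the same reason, $\rho_n(g)-\pi_n(g)\to\pi'(g)-\pi(g)$ in norm.

Put $Y=X\times(\N\cup\{\infty\})$, $\pi_\infty=\pi$, and $\rho_\infty=\pi'$. The families $\mathbf e=(\pi_n(\fq))_n$ and $\mathbf a=(\rho_n(\fq))_n$ are multipliers of $C(Y,\cK)$, and $\mathbf a-\mathbf e\in C(Y,\cK)$. After discarding finitely many $n$, we have $\|\mathbf a^2-\mathbf a\|_\infty<\frac14$. So $\chi(\mathbf a)$ is an idempotent congruent to $\mathbf e$ modulo $C(Y,\cK)$.

The class $[\chi(\mathbf a),\mathbf e]\in K^0(Y)$ restricts on $X\times\{\infty\}$ to $[\pi'(\fq),\pi(\fq)]$. On $X\times\{n\}$ the two idempotents agree on $H_n^\perp\otimes\C^N$. So the class restricts there to $[E_{\rho_n}]-[E_{\pi_n}]$, where $\rho_n$ and $\pi_n$ are now regarded as acting on $H_n$. The restrictions of a vector bundle on $Y$ to $X\times\{n\}$ and $X\times\{\infty\}$ are isomorphic for large $n$. Discarding finitely many more terms completes the proof.
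\end{proof}

\section{Proof of Main Results}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\Gamma$ is $p$-stable.

(1) Assume $2\le Q<p$. The family $\cA_p$ separates the boundary, by Theorem~\ref{known}(1). By Theorem~\ref{lp}(1), the differential of each of its members is an $\ell^p$-limit of elements of $Z_2$. Proposition~\ref{modulus}, with $q=2$ and $r=p$, gives $Q<2$, a contradiction.

(2) Assume $p\le Q<2$. A residually finite hyperbolic group is virtually torsion-free. By Theorem~\ref{known}(4), the cohomological dimension of $\Gamma$ over $\R$ is at most two. Let $\partial:C_2\to C_1$ be the boundary map on finite real chains of the Cayley complex, so that $\partial$ is the transpose of $T$. The module $\partial C_2$ is a second syzygy of the trivial module, hence is projective over $\R\Gamma$. So $\partial$ has an equivariant section $\varsigma:\partial C_2\to C_2$.

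Let $\Theta$ be the transpose of $\varsigma\partial$. It is a $\Gamma$-operator, and $\Theta T=T$ because $\partial\varsigma\partial=\partial$. For each $w\in R$, extend the functional $\delta_{e,w}\circ\varsigma$ from $\partial C_2$ to a linear functional $\alpha_w$ on $C_1$. Then $T\alpha_w=\Theta\delta_{e,w}$, which is finitely supported. Since $2>Q$, Lemma~\ref{degree2} shows that $\Theta\delta_{e,w}\in T\ell^2$. Thus Lemma~\ref{project} applies, with $2\le r<\infty$.

Let $F\in\cA_2$, and choose finitely supported $z_n\to dF$ in $\ell^2$. Then $\Pi z_n\in Z_p$, and
$$\|dF-\Pi z_n\|_r\le\|dF-z_n\|_2+C\|Tz_n\|_2\to0.$$
The family $\cA_2$ separates the boundary. Proposition~\ref{modulus}, with $q=p$, gives $Q<p$, a contradiction.
\end{proof}

\begin{remark}
The groups mentioned after Theorem~\ref{main} do have $Q\ge2$. If the virtual cohomological dimension is at least three, this is Theorem~\ref{known}(4). If $\Gamma$ is not virtually free and $Q<2$, then a function in $\cA_2$ that is nonconstant on the boundary gives a nonzero class in $H^1(\Gamma,\ell^2(\Gamma))$, so $\Gamma$ does not have property~(T).
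\end{remark}

\begin{proof}[Proof of Corollary~\ref{classification}]
A virtually free group has $H^2(\Gamma,V)=0$ for every $\R\Gamma$-module $V$. So (1) implies (2), by Theorem~\ref{criterion}, and (2) clearly implies (3). Suppose that $\Gamma$ is not virtually free. If $Q<2$, then Theorem~\ref{main}(2) shows that $\Gamma$ is not $1$-stable. If $Q\ge2$, then Theorem~\ref{main}(1) shows that it is not $p$-stable for any finite $p>Q$. In both cases (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chern}]
If $\Gamma$ is free there is nothing to prove. Otherwise the first assertion follows from Lemma~\ref{summable} and Proposition~\ref{transplant}. Flat bundles have zero rational Chern character in positive degrees, so $\ch_k(E_{\rho_n})=\ch_k(x)$ for $k\ge1$. The second assertion follows because the Chern character is a rational isomorphism on finite complexes.

Suppose that representations $\psi_n$ approximate $\rho_n$, even just in the operator norm. Then the idempotents $\chi(\rho_n(\fq))$ and $\psi_n(\fq)$ are eventually close, so $E_{\rho_n}\cong E_{\psi_n}$. This forces $\ch_k(x)=0$, and proves the last assertion.
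\end{proof}

\begin{proof}[Proof of Corollary~\ref{F4}]
Bader and Sauer proved that every cocompact lattice in $F_4^{-20}$ has vanishing cohomology in degrees $1$, $2$, and $3$ with arbitrary unitary coefficients~\cite{BS}; see also the introduction of~\cite{BSsurvey}. This gives the statement about finite index subgroups, and Theorem~\ref{criterion} gives Frobenius stability. The group $\Gamma$ is hyperbolic and linear, hence residually finite, and $Q=22$~\cite{Pansu}. Its classifying space is a closed oriented $16$-manifold, so $H^{16}(\Gamma;\Q)\ne0$. Now apply Theorem~\ref{chern}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thresholds}]
Choose a $4\times4$ generalized Cartan matrix whose Coxeter diagram is a cycle with labels $4,3,3,3$. All proper subdiagrams are spherical, and the Coxeter group is generated by the reflections in a compact tetrahedron in $\mathbb H^3$. For a large prime $l$, let $\Gamma$ be the positive unipotent subgroup of the associated Kac--Moody group over $\mathbb F_l$. Let $K_1,\dots,K_4$ be the simple root groups, and put $K_I=\langle K_i:i\in I\rangle$. We use the following known facts.
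\begin{enumerate}
\item[(a)] The groups $K_I$ with $|I|\le3$ are finite, and $\Gamma$ is their amalgam~\cite{AM}. In particular $\Gamma$ is finitely presented.
\item[(b)] Let $P_i,P_{ij}\in\R\Gamma$ be the averages over $K_i$ and $K_{\{i,j\}}$. For $i\ne j$, the element $P_iP_j-P_{ij}$ has norm at most $\sqrt{2/l}$ in every unitary representation~\cite[Section 7]{CCKW}. For large $l$ it follows that $\Gamma$ has property~(T)~\cite{DJ}.
\item[(c)] The infinite group $\Gamma$ acts faithfully on the positive building and fixes a chamber, and it acts with finite stabilizers on the negative building~\cite{Marquis}. These buildings have bounded degree, so $\Gamma$ is residually finite. Realized with hyperbolic tetrahedra, they are CAT$(-1)$ \cite{Davis}.
\end{enumerate}

We first prove instability. The action on the negative building has finite critical exponent. Its limit set has at least three points. Otherwise a subgroup of index at most two would fix a boundary point and be amenable~\cite{Adams}, which is impossible for an infinite Kazhdan group. By a theorem of Bourdon, Martin, and Valette~\cite{BMV}, such an action forces $Z_p\ne\overline{d\ell^p(\Gamma)}$ for all $p>1$ above the critical exponent. On the other hand, property~(T) gives $Z_2=d\ell^2(\Gamma)$. So $Z_2$ is not dense in $Z_p$ for large $p$, and by Theorem~\ref{lp}(1), $\Gamma$ is not $p$-stable.

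We now prove stability. Let $p\in[p_0,p_1]$, and let $V$ be as in Theorem~\ref{criterion}, defined by an asymptotic homomorphism $\rho_n$. Evaluating $\Ad\rho_n$ on $P_iP_j-P_{ij}$ gives operators on matrices with norm at most $2$ on $\cS_1$ and for the operator norm. The ultraproduct of the spaces $(M_{k_n},\|\cdot\|_2)$ is a unitary representation of $\Gamma$. So by (b), the norms of these operators on $\cS_2$ have ultralimit at most $\sqrt{2/l}$. By Riesz--Thorin interpolation,
$$\|P_iP_j-P_{ij}\|_{V\to V}\le\eta:=2(2/l)^{1/\max\{p_0',p_1\}}.$$
Note that $\eta\to0$ as $l\to\infty$.

By (a), $\Gamma$ acts on a simply connected complex with a tetrahedron as strict fundamental domain, whose proper faces have stabilizers $K_I$. These stabilizers are finite, so $H^2(\Gamma,V)$ embeds in the equivariant cellular cohomology of this complex in degree two. An equivariant 2-cocycle is a tuple $v_i\in V^{K_i}$ with $\sum_iv_i=0$. It is a coboundary if $v_i=\sum_{j\ne i}u_{ij}$ for some $u_{ij}=-u_{ji}\in V^{K_{\{i,j\}}}$.

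Put $\Sigma=P_1+\dots+P_4$, and let $h$ be the cubic polynomial with $h(k)=1/k$ for $k=1,\dots,4$. The identity $P_i\Sigma h(\Sigma)=P_i$ holds for commuting idempotents. Since $\|[P_i,P_j]\|\le2\eta$, it holds on $V$ up to $O(\eta)$, with an absolute constant. Given a cocycle $(v_i)$, set $u_{ij}=P_{ij}h(\Sigma)(v_i-v_j)$. Up to errors $O(\eta\max_k\|v_k\|)$, and using $P_jv_j=v_j$, we have
$$\sum_{j\ne i}u_{ij}\approx\sum_jP_iP_jh(\Sigma)(v_i-v_j)\approx P_i\Sigma h(\Sigma)v_i-P_ih(\Sigma)\sum_jv_j\approx v_i.$$
So for large $l$, each cocycle is the coboundary of a cochain of comparable norm, plus a cocycle of at most half its norm. Iterating and summing shows that $H^2(\Gamma,V)=0$. By Theorem~\ref{criterion}, $\Gamma$ is $p$-stable.

For the last assertion, start with the exponent $2$. At each step, take a group that is stable for all the exponents chosen so far, and choose the next exponent so large that this group is unstable.
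\end{proof}

\begin{proof}[Proof of Theorem~\ref{trace}]
Choose a finite aspherical presentation of $\Gamma$, and suppose that $\Gamma$ is $1$-stable. Since $b_2^{(2)}(\Gamma)=0$, the space $T\ell^2$ is dense in $\ell^2(\Gamma\times R)$. So Lemma~\ref{project} applies with $p=1$ and $\Theta=1$.

The Euler characteristic of $\Gamma$ equals $-b_1^{(2)}(\Gamma)\le0$. Hence $b_1(\Gamma)\ge1$, and there is a nonzero homomorphism $\phi:\Gamma\to\R$. Let $z=\sum_s\phi(s)\delta_{e,s}$. For each $w\in R$ we have $\sum_xTz(x,w)=\phi(w)=0$. The formula for $\Pi$ therefore gives
$$\sum_{x\in\Gamma}\Pi z(x,s)=\phi(s)\quad\text{for all }s\in S.$$

Write $\Pi z=df$, and let $f_t$ be the indicator function of $\{f>t\}$. Then $df=\int_\R df_t\,dt$ and $\int_\R\|df_t\|_1\,dt=\|df\|_1<\infty$. So for almost every $t$, the set $\{f>t\}$ has finite edge boundary. As $\Gamma$ is one-ended, this set is finite or cofinite, and hence $\sum_xdf_t(x,s)=0$. By Fubini's theorem, $\phi(s)=\sum_xdf(x,s)=0$ for all $s$, a contradiction.
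\end{proof}

\end{document}
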